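# Normal transport in an open chain of rotors with momentum conserving noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of coupled rotors between two Langevin baths. Neighbouring rotors exchange their momenta at random times, so the bulk dynamics conserves both energy and angular momentum. With harmonic springs this noise leads to a divergent conductivity. We prove that for every smooth periodic interaction, every temperature and every positive exchange rate, the thermal conductivity and the viscosity stay bounded above and below as the chain grows. The Green–Kubo integrals are bounded as well. We also obtain an Arrhenius lower bound on the viscosity, which is asymptotically exact for strong noise, and we show that a torque can drive energy against the temperature gradient.

## 1. Introduction

One-dimensional chains that conserve momentum usually violate Fourier's law: their conductivity grows with their length [15]. The chain of coupled rotors is the standard exception. Simulations have shown since 2000 that its conductivity is finite, and very large at low temperature [7, 8]. The accepted explanation is that the stretch of a bond is an angle. It is lost whenever the bond crosses the potential barrier (a *phase slip*), and sound modes disappear [5, 18]. Angular momentum and energy should then diffuse together, which produces the uphill energy currents observed in [10].

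Rigorous work on such questions usually adds a conservative noise to the Hamiltonian dynamics. When the noise destroys momentum conservation, the Green–Kubo conductivity of anharmonic chains is finite [3, 4, 17]. When it preserves momentum, the harmonic chain remains anomalous [2, 11, 13, 16], and simulations indicate the same for Fermi–Pasta–Ulam chains [15]. Normal transport with conserved momentum was proved in [12] for a harmonic chain whose sound speed vanishes.

For nonlinear chains with momentum conserving noise, the general estimate of Basile, Bernardin and Olla [2] allows the Green–Kubo integral to grow like $\sqrt t$. We know of no better bound for rotors. That estimate discards the Hamiltonian part of the generator, so it cannot distinguish rotors from harmonic springs.

In this article we show that the rotor chain with momentum conserving noise conducts normally. Theorem 3.1 bounds the conductivity and the viscosity of the open chain uniformly in its length. Theorem 3.2 identifies them for strong noise. Theorem 3.3 concerns uphill diffusion, and Theorem 3.4 replaces the bound $\sqrt t$ by a constant. The interaction need not be small or convex.

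We follow the strategy used by Komorowski, Olla and Simon [1] for a harmonic chain whose noise does not conserve momentum. They write the current through a fluctuation-dissipation relation, sum it along the chain, and control what remains by the entropy production, which is itself proportional to the current.

Their relation is exact and local, and rotors admit no such relation (Remark 4.4). The new ingredient here is an explicit, exponentially localized substitute that describes phase slips. It depends on the temperature, which fluctuates in the chain, so we expand it to third order in local temperature estimators. The fourth order remainder is treated by a dyadic replacement of the kind introduced by Gonçalves and Jara [9].

Two limitations should be stated. The transport coefficients are those of linear response, so the driving tends to zero before the length tends to infinity. Also, at a fixed exchange rate we prove two-sided bounds, and we do not prove that the coefficients converge.

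Section 2 defines the model and Section 3 states the results. Section 4 deduces the stationary results from the fluctuation-dissipation relation, which is proved in Section 5. The appendices construct the stationary state and treat the Green–Kubo integrals.

## 2. Microscopic dynamics and macroscopic behaviour

### 2.1. Open chain of rotors

A configuration consists of momenta $p_0,\dots,p_n\in\mathbb R$ and relative angles $r_1,\dots,r_n\in\mathbb R/2\pi\mathbb Z$. The potential $V$ is any smooth $2\pi$-periodic function, for instance $V(r)=1-\cos r$. The site energies are $\mathcal E_0=p_0^2/2$ and $\mathcal E_x=p_x^2/2+V(r_x)$ for $x\ge1$.

Write $\partial_x=\partial_{p_x}$. Let $\nabla_xf$ be the change in $f$ when $p_{x-1}$ and $p_x$ are exchanged. The generator is
$$
A+\gamma\sum_{x=1}^n\nabla_x+B_-+B_+,\qquad
A=\sum_{x=1}^n\Big[(p_x-p_{x-1})\partial_{r_x}-V'(r_x)(\partial_x-\partial_{x-1})\Big],
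$$
$$
B_-=\tilde\gamma\big(T_-\partial_0^2-(p_0-\omega_-)\partial_0\big),\qquad
B_+=\tilde\gamma\big(T_+\partial_n^2-(p_n-\omega_+)\partial_n\big),
$$
where $\gamma,\tilde\gamma>0$. The baths have temperatures $T_\pm$ and apply torques $\tilde\gamma\omega_\pm$.

We treat the two conserved quantities together, using the following notation. The constant $\Lambda$ is defined in (3.1).

| | density $Q_x$ | $w(p)$ | $\sigma^2$ | $\Lambda_*$ |
|---|---|---|---|---|
| momentum | $p_x$ | $p$ | $T$ | $\Lambda$ |
| energy | $\mathcal E_x$ | $p^2/2$ | $T^2/2$ | $1$ |

Put $w_x=w(p_x)$. The generator maps $Q_x$ to $j_x-j_{x+1}$, where $j_0=B_-w_0$, $j_{n+1}=-B_+w_n$, and
$$
j_x=j^A_x+\gamma\nabla_xw_x,\qquad j_x^A=-w'(p_{x-1})V'(r_x),\qquad 1\le x\le n. \tag{2.1}
$$

### 2.2. Macroscopic equations

In the diffusive scaling one expects the angular velocity $\omega(t,u)$ and the temperature $T(t,u)$ to satisfy
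$$
\partial_t\omega=\partial_u(\eta\,\partial_u\omega),\qquad
\partial_t\big(e(T)+\tfrac12\omega^2\big)=\partial_u\big(\kappa\,\partial_uT+\eta\,\omega\,\partial_u\omega\big).
$$
Here $e(T)$ is the internal energy, $\kappa$ the conductivity and $\eta$ the viscosity [5, 18]. These equations serve only as a guide. They presuppose that $\kappa$ and $\eta$ are finite, which is the question studied here.

### 2.3. Stationary non-equilibrium states

Fix $T>0$. Let $\mu$ be the product measure under which each $p_x$ is centred Gaussian with variance $T$ and each $r_x$ has density proportional to $e^{-V/T}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. Note that $\sigma^2$ is the variance of $w_x$.

Let $\mathcal C$ be the space of smooth functions which, with all their derivatives, grow at most polynomially in the momenta. Let $\mathcal V$ be its completion for the norm $(\|f\|^2+\|\partial_0f\|^2+\|\partial_nf\|^2)^{1/2}$.

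**Proposition 2.1.** *Let $T_\pm=T\pm\delta/2$ and $\omega_\pm=\pm\omega/2$. For each $n$ and all sufficiently small $(\delta,\omega)$, there is exactly one invariant probability measure whose density with respect to $\mu$ belongs to $\mathcal V$. This density is an analytic $\mathcal V$-valued function of $(\delta,\omega)$.*

The proof is in Appendix A. Denote by $J^p(\delta,\omega)$ and $J^e(\delta,\omega)$ the stationary means of the currents (2.1). They do not depend on $x$. The conductivity and the viscosity of the finite chain are
$$
\kappa_n=-n\,\partial_\delta J^e(0,0),\qquad \eta_n=-n\,\partial_\omega J^p(0,0).
$$

Adding $\bar\omega$ to all momenta gives the stationary state for $\omega_\pm=\bar\omega\pm\omega/2$. By (2.1), its energy current is
$$
J^e+\bar\omega J^p. \tag{2.2}
$$

## 3. Main results

**Theorem 3.1 (Normal transport).** *For all $T,\gamma,\tilde\gamma>0$ there are constants $0<c<C<\infty$ such that*
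$$
c\le\kappa_n\le C,\qquad c\le\eta_n\le C\qquad\text{for all }n\ge1 .
$$

To describe the size of the coefficients, set
$$
Z_\pm=\int_0^{2\pi}e^{\pm V(r)/T}\,dr,\qquad \Lambda=\frac{Z_+Z_-}{4\pi^2}. \tag{3.1}
$$
This is the factor of Lifson and Jackson [14] for diffusion in a periodic potential.

**Theorem 3.2 (Bounds on the transport coefficients).** *For every $\varepsilon>0$ there is $C=C(V,T,\varepsilon)$ such that, for all $\gamma,\tilde\gamma>0$,*
$$
\frac\gamma2\le\liminf_{n\to\infty}\kappa_n\le\limsup_{n\to\infty}\kappa_n\le(1+\varepsilon)\frac\gamma2+\frac C\gamma,
$$
$$
\gamma\Lambda\le\liminf_{n\to\infty}\eta_n\le\limsup_{n\to\infty}\eta_n\le(1+\varepsilon)\gamma\Lambda+\frac C\gamma .
$$

As $T\to0$ we have $T\log\Lambda\to\max V-\min V$. The viscosity is therefore at least of Arrhenius size for every $\gamma$, and it is asymptotic to $\gamma\Lambda$ as $\gamma\to\infty$. For $V=1-\cos r$ one finds $\Lambda=I_0(1/T)^2\sim Te^{2/T}/2\pi$, where $I_0$ is the modified Bessel function.

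**Theorem 3.3 (Uphill diffusion).** *Let $\omega_-=0$, $\omega_+=\omega$ and $T_\pm=T\mp\lambda\omega^2/2$, with $\lambda>0$. For each $n$, as $\omega\to0$, the stationary energy current equals*
$$
\frac1n\Big(\lambda\kappa_n-\frac{\eta_n}2\Big)\omega^2+O(|\omega|^3).
$$
*In particular, there is $\lambda_*>0$, independent of $n$, such that for $\lambda<\lambda_*$ the energy flows towards the hotter bath for all sufficiently small $\omega\ne0$. How small $\omega$ must be may depend on $n$.*

**Theorem 3.4 (Green–Kubo integrals).** *Let $T_\pm=T$ and $\omega_\pm=0$, and start the process from $\mu$. There is $C=C(V,T,\gamma,\tilde\gamma)$ such that, for both currents,*
$$
\frac1{nt}\,\mathbb E\Big[\Big(\int_0^t\sum_{x=1}^nj^A_x(s)\,ds\Big)^2\Big]\le C\qquad\text{for all }1\le t\le n .
$$

## 4. The stationary state

From now on $L$ and $B_\pm$ denote the equilibrium operators, with $T_\pm=T$ and $\omega_\pm=0$. In $L^2(\mu)$ the operator $A$ is antisymmetric, and $L-A$ is symmetric:
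$$
-\langle f,(L-A)g\rangle=\mathcal D(f,g):=\frac\gamma2\sum_{x=1}^n\langle\nabla_xf,\nabla_xg\rangle+\tilde\gamma T\big(\langle\partial_0f,\partial_0g\rangle+\langle\partial_nf,\partial_ng\rangle\big).
$$
We write $\mathcal D(f)=\mathcal D(f,f)$ and $d(f)=\sum_x\|\nabla_xf\|^2$. We shall often use the identity $\langle f,\nabla_xg\rangle=-\frac12\langle\nabla_xf,\nabla_xg\rangle$.

### 4.1. Linear response and entropy production

For each of the two conserved quantities, Appendix A provides a centred $U\in\mathcal V$ such that
$$
\langle U,Lg\rangle=\langle B_+w_n,g\rangle\quad(g\in\mathcal C),\qquad \mathcal D(U)=-\langle B_+w_n,U\rangle. \tag{4.1}
$$
It also shows that, with $G=-\langle U,j_x\rangle$,
$$
\eta_n=\frac{nG}{\sigma^2}\ \ \text{(momentum)},\qquad \kappa_n=\frac{nG}{2\sigma^2}\ \ \text{(energy)}. \tag{4.2}
$$

The following is the linearized form of the entropy production formula of [1].

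**Proposition 4.1 (Entropy production).** *The number $G$ does not depend on $x\in\{1,\dots,n\}$, and*
$$
G=\frac\gamma2\,d(U)+\tilde\gamma T\|\partial_0U\|^2+\tilde\gamma T\|\partial_n(U-w_n)\|^2. \tag{4.3}
$$
*Moreover, for every $F\in\mathcal C$ with $\partial_0F=0$,*
$$
\langle U,AF\rangle=\frac\gamma2\sum_{y=1}^n\langle\nabla_yU,\nabla_yF\rangle+\tilde\gamma T\langle\partial_n(U-w_n),\partial_nF\rangle. \tag{4.4}
$$

*Proof.* Integration by parts gives $\langle B_+w_n,g\rangle=-\tilde\gamma T\langle\partial_nw_n,\partial_ng\rangle$. Hence (4.4) is a rewriting of the first identity in (4.1).

Apply that identity to $g=\sum_{y\ge x}Q_y$, for which $Lg=j_x+B_+w_n$. We obtain
$$
G=\tilde\gamma T\big(\|\partial_nw_n\|^2-\langle\partial_nU,\partial_nw_n\rangle\big).
$$
The second identity in (4.1) reads $\mathcal D(U)=\tilde\gamma T\langle\partial_nU,\partial_nw_n\rangle$. Expanding the last square in (4.3) now gives the claim. ∎

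**Proposition 4.2 (Lower bound).** *For all $n\ge1$,*
$$
\frac{nG}{\sigma^2}\ge\Big(\frac1{\sqrt{\gamma\Lambda_*}}+\frac2{\sqrt{\tilde\gamma n}}\Big)^{-2}.
$$

*Proof.* For the energy take $h=1$, and for the momentum take $h(r)=2\pi e^{V(r)/T}/Z_+$. In both cases $\|h(r_x)\|^2=1/\Lambda_*$. We claim that
$$
\langle U,w_n-w_0\rangle=\sum_{x=1}^n\langle U,h(r_x)(w_x-w_{x-1})\rangle. \tag{4.5}
$$
For the energy the sum telescopes. For the momentum, $1-h$ has zero integral over the circle, so it is the derivative of a periodic function $u$. Then (4.5) is (4.1) applied to $g=\sum_xu(r_x)$.

By (4.3), the right side of (4.5) satisfies
$$
\frac12\sum_x\langle\nabla_xU,h(r_x)\nabla_xw_x\rangle\le\sigma\Big(\frac{nG}{\gamma\Lambda_*}\Big)^{1/2}.
$$
For $y\in\{0,n\}$, the Gaussian Poincaré inequality gives $|\mathrm{Cov}(f,w_y)|\le\sigma\sqrt T\|\partial_yf\|$. Apply it to $U$ at $y=0$ and to $U-w_n$ at $y=n$. By (4.3), the left side of (4.5) is at least $\sigma^2-2\sigma(G/\tilde\gamma)^{1/2}$. Comparing the two bounds proves the proposition. ∎

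### 4.2. Elements of the proofs of Theorems 3.1–3.3

The upper bounds rest on the next statement, which is proved in Section 5.

**Proposition 4.3 (Decomposition of the current).** *Let $\varepsilon\in(0,1)$. There are $x_0\ge2$ and $C$, depending only on $V,T,\varepsilon$, with the following property. For every $n\ge x_0$ there are $F,R\in\mathcal C$ such that*
$$
\sum_{x=x_0}^nj^A_x=AF+R \tag{4.6}
$$
*and:*

(i) *the functions $\xi_y=\nabla_yF-\mathbf 1_{\{y\ge x_0\}}\nabla_yw_y$ satisfy $\|\xi_y\|^2\le2(1+2\varepsilon)\sigma^2\Lambda_*$ for $1\le y\le n$;*

(ii) *$\partial_0F=0$, $\|\partial_nF\|\le C$ and $\mathrm{Var}\,F\le Cn$;*

(iii) *$|\langle R,f\rangle|\le C\big(\sqrt{n\,d(f)}+\|\partial_0f\|\log n\big)$ for all $f\in\mathcal V$.*

**Remark 4.4.** If $V$ is not constant, the momentum current cannot be written as $LF$ plus a discrete gradient with smooth local functions, as the energy current is in [1]. Indeed, a configuration with all $r_x=r$ and all momenta equal is fixed by the bulk dynamics, yet it carries the current $-V'(r)$. The function $F$ above depends on $T$ and has unbounded range.

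*Proof of Theorems 3.1 and 3.2.* Sum $G=-\langle U,j_x\rangle$ over $x_0\le x\le n$. By (2.1), (4.6) and (4.4),
$$
-(n-x_0+1)G=\frac\gamma2\sum_{y=1}^n\langle\nabla_yU,\xi_y\rangle+\tilde\gamma T\langle\partial_n(U-w_n),\partial_nF\rangle+\langle U,R\rangle .
$$
Each occurrence of $U$ on the right is controlled by (4.3). With (i)–(iii) we get
$$
(n-x_0+1)\,G\le\sqrt G\,\Big(\sqrt{(1+2\varepsilon)\gamma\sigma^2\Lambda_*\,n}+C\sqrt{2n/\gamma}+C'\log n\Big),
$$
where $C'$ may also depend on $\tilde\gamma$. Therefore
$$
\limsup_{n\to\infty}\frac{nG}{\sigma^2}\le(1+\varepsilon)(1+2\varepsilon)\gamma\Lambda_*+\frac{C(V,T,\varepsilon)}\gamma .
$$
Since $\varepsilon$ is arbitrary, this bound, Proposition 4.2 and (4.2) give Theorem 3.2. For each $n$ the number $G$ is finite and positive, so Theorem 3.1 follows. ∎

*Proof of Theorem 3.3.* The reflection $(r_x,p_x)\mapsto(r_{n+1-x},-p_{n-x})$ preserves $\mu$ and $\mathcal V$. It maps the dynamics with parameters $(\delta,\omega)$ to the one with parameters $(-\delta,\omega)$.

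Put $x'=n+1-x$. The reflection sends the momentum current $j_x$ to $j_{x'}$. It sends the energy current $j_x$ to $-j_{x'}+AV(r_{x'})$, and the last term has zero stationary mean. By uniqueness, $J^p$ is even in $\delta$ and $J^e$ is odd in $\delta$.

By analyticity,
$$
nJ^p=-\eta_n\omega+O(\delta^2+\omega^2),\qquad nJ^e=-\kappa_n\delta+O\big(|\delta|(|\delta|+|\omega|)\big).
$$
Insert $\delta=-\lambda\omega^2$ and $\bar\omega=\omega/2$ in (2.2) to obtain the expansion. Finally take $\lambda_*=\inf_n\eta_n/(2\kappa_n)$, which is positive by Theorem 3.1. ∎

## 5. The fluctuation-dissipation relation

Constants in this section do not depend on $n$, $\gamma$ or $\tilde\gamma$.

### 5.1. Two Poincaré inequalities

Let $m$ be a finitely supported probability measure on $\mathbb R$. We write $E_m$ for the expectation in which the momenta under consideration are independent with law $m$, all other variables being frozen.

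Call $g\in\mathcal C$ *neutral* on an interval of sites $I$ if its expectation $E_m$ over $(p_y)_{y\in I}$ vanishes for every $m$. Let $d_I(f)$ be the sum of $\|\nabla_yf\|^2$ over those $y$ with $y-1,y\in I$.

**Lemma 5.1.** *If $g$ is neutral on $I$, then $|\langle g,f\rangle|\le|I|\,\|g\|\,d_I(f)^{1/2}$.*

*Proof.* Let $N=|I|$ and $m=\sum_{i=1}^Nt_i\delta_{s_i}$. Then $E_mg$ is a homogeneous polynomial of degree $N$ in $(t_i)$. It vanishes on the simplex, hence identically. Its coefficient of $t_1\cdots t_N$ is the sum of $g$ over all permutations of $(s_1,\dots,s_N)$. So the symmetrization of $g$ over $I$ is zero.

The walk on the symmetric group that performs each adjacent transposition at rate one has spectral gap $2-2\cos(\pi/N)\ge4/N^2$, see [6]. Hence $f$ is within distance $N\,d_I(f)^{1/2}$ of its symmetrization, and the lemma follows. ∎

We shall sum this bound over $x$, with intervals $I(x)$ that are translates by $x$ of a fixed interval of length $N$. Each bond lies in at most $N$ of them, so
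$$
\sum_x d_{I(x)}(f)^{1/2}\le\big(nN\,d(f)\big)^{1/2}. \tag{5.1}
$$

**Lemma 5.2.** *Let $\Pi_x$ be the $\mu$-average over $p_0,\dots,p_x$. Then*
$$
\|f-\Pi_xf\|^2\le2(x+1)^2\big(d(f)+T\|\partial_0f\|^2\big).
$$

*Proof.* Let $e_y$ be the average over $p_y$ alone. Let $\tilde f$ be $f$ composed with the $y$ adjacent exchanges that bring $p_y$ to site $0$. Then
$$
\|f-e_yf\|\le\|f-\tilde f\|+\|\tilde f-e_y\tilde f\|\le\big(y\,d(f)\big)^{1/2}+\sqrt T\|\partial_0f\|.
$$
Conclude with the Efron–Stein inequality $\|f-\Pi_xf\|^2\le\sum_{y\le x}\|f-e_yf\|^2$. ∎

### 5.2. The phase slip identity

For $\theta$ near $T$ and $1\le x\le k\le n$, define
$$
b_\theta(r)=\varepsilon\exp\Big(\frac{V(r)-\max V}{\theta}\Big),\qquad
\psi_{x,k}(\theta)=\prod_{i=x+1}^k\big(1-b_\theta(r_i)\big),
$$
with $\psi_{x,x}=1$.

One can view $\psi_{x,k}$ as a displacement of rotor $k$. It opens bond $x$ by one unit and closes the later bonds, mostly those near the top of the barrier. Closing a bond at a rate proportional to $e^{V/\theta}$ preserves its Gibbs law at temperature $\theta$. This is possible only because the bond variable lives on a circle.

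Let $a_k=Ap_k=V'(r_{k+1})-V'(r_k)$, where the undefined terms $V'(r_0)$ and $V'(r_{n+1})$ are set to zero.

**Lemma 5.3.** *For $1\le x\le n$,*
$$
\sum_{k=x}^n(a_k+\theta\partial_{r_k})\psi_{x,k}(\theta)=-V'(r_x). \tag{5.2}
$$

*Proof.* For $k>x$ we have $\psi_{x,k}-\psi_{x,k-1}=-b_\theta(r_k)\psi_{x,k-1}$. Summation by parts gives
$$
\sum_{k=x}^na_k\psi_{x,k}=-V'(r_x)+\sum_{k>x}V'(r_k)b_\theta(r_k)\psi_{x,k-1}.
$$
Since $\theta b_\theta'=V'b_\theta$, the $k$-th term of the last sum equals $-\theta\partial_{r_k}\psi_{x,k}$. Also $\partial_{r_x}\psi_{x,x}=0$. ∎

Expand $\psi_{x,k}(\theta)=\sum_{\nu\ge0}(\theta-T)^\nu\psi^{(\nu)}_{x,k}$. We have $0\le1-b_T\le1-\min b_T<1$. Hence $|1-b_\theta|$ is bounded by a constant smaller than one on a small complex disc around $T$. By Cauchy's estimates there are $\varrho<1$ and $C$, depending on $V,T,\varepsilon$, such that
$$
|\psi^{(\nu)}_{x,k}|+\sum_i|\partial_{r_i}\psi^{(\nu)}_{x,k}|\le C\varrho^{k-x},\qquad 0\le\nu\le3. \tag{5.3}
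$$

### 5.3. Construction of the corrector

Fix an integer $\ell\ge1$, to be chosen in the proof of (i), and set $x_0=32\ell+1$. For $x\ge x_0$, consider the blocks to the left of $x$ given by
$$
I_i=\{y:\ 2^i\ell<x-y\le2^{i+1}\ell\},\qquad |I_i|=2^i\ell .
$$
We use only blocks contained in $\{1,\dots,n\}$. These always include $I_0,\dots,I_4$. The dependence on $x$ of the blocks, and of the variables built from them, is not displayed.

Let $\bar p_i$ be the mean of the momenta in $I_i$. For $i\ge1$ put
$$
z_i=\frac1{|I_i|-1}\sum_{y\in I_i}(p_y-\bar p_i)^2-T .
$$
Set $D_0=1$ and $D_\nu=z_1\cdots z_\nu$. If $m$ has variance $\theta$, then
$$
E_mz_i=\theta-T,\qquad E_mAz_i=0. \tag{5.4}
$$
The second identity holds because $Az_i$ is a multiple of $\sum_{y\in I_i}(p_y-\bar p_i)a_y$. Under $\mu$ the $z_i$ are independent and centred, and $\|z_i\|^2=2T^2/(|I_i|-1)$.

Define
$$
(u_k,v)=(p_k,\ 1)\quad\text{for the momentum},\qquad
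(u_k,v)=\big(\bar p_0\,p_k-\tfrac12\bar p_0^{\,2},\ \bar p_0\big)\quad\text{for the energy}.
$$
The corrector is
$$
F=\sum_{x=x_0}^n\sum_{k=x}^nF_{x,k},\qquad F_{x,k}=\sum_{\nu=0}^3D_\nu\,u_k\,\psi^{(\nu)}_{x,k}.
$$
We compare $AF_{x,k}$ with
$$
W_{x,k}=v\sum_{\nu=0}^3\Big(D_\nu\,(a_k+T\partial_{r_k})\psi^{(\nu)}_{x,k}+D_{\nu+1}\,\partial_{r_k}\psi^{(\nu)}_{x,k}\Big).
$$

**Lemma 5.4.** *The function $W_{x,k}-AF_{x,k}$ is neutral on $[x-32\ell,k]$, and its norm is at most $C\varrho^{k-x}$. Moreover,*
$$
\sum_{k=x}^nW_{x,k}=v\big(-V'(r_x)+c_xD_4\big),\qquad c_x:=\sum_{k=x}^n\partial_{r_k}\psi^{(3)}_{x,k},\qquad |c_x|\le C. \tag{5.5}
$$

*Proof.* The bounds follow from (5.3), and both functions involve only momenta in $[x-32\ell,k]$.

Let $m$ have variance $\theta$, and put $M=E_mv$. We apply the Leibniz rule to $D_\nu u_k\psi^{(\nu)}_{x,k}$. The sets $I_0,\dots,I_4$ and $[x,k]$ are disjoint, so the expectations factorize.

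- The terms in which $A$ acts on $D_\nu$ have zero mean, by (5.4).
- We have $E_mAu_k=Ma_k$. For the energy this holds because $Au_k=\bar p_0a_k+(p_k-\bar p_0)A\bar p_0$, and $A\bar p_0$ depends only on the angles.
- We have $A\psi^{(\nu)}_{x,k}=\sum_{i=x+1}^k(p_i-p_{i-1})\partial_{r_i}\psi^{(\nu)}_{x,k}$. For these $i$, $E_m[u_k(p_i-p_{i-1})]=M\theta\,\mathbf 1_{\{i=k\}}$.

Therefore
$$
E_mAF_{x,k}=M\sum_{\nu=0}^3(\theta-T)^\nu(a_k+\theta\partial_{r_k})\psi^{(\nu)}_{x,k}=E_mW_{x,k}.
$$

Finally, for $0\le\nu\le3$, the coefficient of $vD_\nu$ in $\sum_kW_{x,k}$ is the coefficient of $(\theta-T)^\nu$ on the left side of (5.2). It equals $-V'(r_x)$ for $\nu=0$ and vanishes for $\nu=1,2,3$. The remaining term is $vc_xD_4$. ∎

### 5.4. Proof of Proposition 4.3

Define $R$ by (4.6).

*Proof of (i).* For the energy set $F^\flat=0$. For the momentum, let $F^\flat$ be the part of $F$ with $\nu=0$:
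$$
F^\flat=\sum_k p_k\Psi_k,\qquad \Psi_k=\sum_{x=x_0}^k\psi_{x,k}(T).
$$

Every term of $F-F^\flat$ contains a factor $\bar p_0$ or $z_1$. By (5.3), the term indexed by $(x,k)$ has norm at most $C\ell^{-1/2}\varrho^{k-x}$, with $C$ independent of $\ell$.

This term is annihilated by $\nabla_y$ unless the bond $(y-1,y)$ contains $k$ or is one of the five bonds at the ends of $I_0,\dots,I_3$. Given $y$ and $k-x$, this leaves at most seven values of $x$. Hence
$$
\|\nabla_y(F-F^\flat)\|\le C(V,T,\varepsilon)\,\ell^{-1/2}. \tag{5.6}
$$

Let $\xi^\flat_y$ be defined like $\xi_y$, with $F^\flat$ in place of $F$. It vanishes for $y<x_0$. For the energy, $\|\xi_y^\flat\|^2\le2\sigma^2$.

For the momentum, we have $\Psi_{x_0-1}=0$ and $\Psi_y=1+(1-b_T(r_y))\Psi_{y-1}$ for $y\ge x_0$. Thus
$$
\xi^\flat_y=(p_{y-1}-p_y)(\Psi_y-\Psi_{y-1}-1)=(p_y-p_{y-1})\,b_T(r_y)\,\Psi_{y-1},
$$
and the three factors on the right are independent under $\mu$.

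Let $m_1$ and $m_2$ be the first two moments of $b_T(r_y)$. Then $m_2\le\varepsilon m_1$ and $m_2/m_1^2=\Lambda$. By induction, $\int\Psi_y\,d\mu\le1/m_1$ and
$$
\|\Psi_y\|^2\le\frac2{m_1}+\big(1-(2-\varepsilon)m_1\big)\|\Psi_{y-1}\|^2 .
$$
It follows that $\|\Psi_y\|^2\le2/\big((2-\varepsilon)m_1^2\big)\le(1+\varepsilon)/m_1^2$. Consequently $\|\xi^\flat_y\|^2\le2(1+\varepsilon)T\Lambda$.

In both cases, (5.6) gives (i) once $\ell=\ell(V,T,\varepsilon)$ is large enough. We fix this $\ell$, and from now on constants may depend on it.

*Proof of (ii).* The function $F$ does not involve $p_0$. Only the terms with $k=n$ involve $p_n$, so $\|\partial_nF\|\le C\sum_x\varrho^{n-x}\le C$.

The function $F_{x,k}$ has norm at most $C\varrho^{k-x}$ and depends only on variables indexed by $[x-32\ell,k]$. Functions with disjoint index sets are independent. Hence $\mathrm{Var}\,F\le Cn$.

*Proof of (iii).* By (5.5),
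$$
R=\sum_{x=x_0}^n\Big[\big(j^A_x+vV'(r_x)\big)+\sum_{k=x}^n\big(W_{x,k}-AF_{x,k}\big)-vc_xD_4\Big]. \tag{5.7}
$$

The first term is zero for the momentum and equals $(\bar p_0-p_{x-1})V'(r_x)$ for the energy. In either case it is neutral on $[x-32\ell,x]$. By Lemmas 5.1 and 5.4 and by (5.1), the first two terms of (5.7) contribute to $|\langle R,f\rangle|$ at most
$$
C\sum_{s\ge0}\varrho^s(32\ell+s+1)^{3/2}\sqrt{n\,d(f)}\le C\sqrt{n\,d(f)} .
$$

The last term is not neutral, and we move it to larger and larger blocks. Put
$$
D^{[i]}=z_{i+1}z_{i+2}z_{i+3}z_{i+4},\qquad\text{so that}\quad D^{[0]}=D_4,\quad \|D^{[i]}\|\le C4^{-i}.
$$
Let $i(x)$ be the largest $i$ with $2^{i+5}\ell<x$.

For $i<i(x)$, (5.4) shows that $vc_x(D^{[i]}-D^{[i+1]})$ is neutral on the interval $I_{i+1}\cup\dots\cup I_{i+5}$. This interval has length at most $C2^i$. By Lemma 5.1 and (5.1),
$$
\sum_{x:\ i(x)>i}\big|\langle vc_x(D^{[i]}-D^{[i+1]}),f\rangle\big|
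\le C\,2^i\,4^{-i}\sqrt{n2^id(f)}=C\,2^{-i/2}\sqrt{n\,d(f)} .
$$
The right side is summable in $i$. This is the step that requires four factors $z_i$.

There remains $vc_xD^{[i(x)]}$. Its norm is at most $Cx^{-2}$, and it is annihilated by $\Pi_x$. Lemma 5.2 gives
$$
\sum_{x=x_0}^n\big|\langle vc_xD^{[i(x)]},f\rangle\big|\le C\sum_{x=x_0}^n\frac1x\big(d(f)^{1/2}+\|\partial_0f\|\big)
\le C\big(d(f)^{1/2}+\|\partial_0f\|\big)\log n .
$$
Adding the three estimates proves (iii). ∎

## Appendix A. Construction of the stationary state

Here $n$ is fixed and constants may depend on it. We prove Proposition 2.1 and the identities (4.1) and (4.2).

The drift of the process is smooth with bounded derivatives, the Brownian noise is additive, and the exchanges are linear maps applied at a constant rate. So for all bath parameters the semigroup preserves $\mathcal C$, with bounds that are locally uniform in time. The same holds for the process generated by $L^*=L-2A$. Consequently $\mathcal C$ is a core for both $L$ and $L^*$ in $L^2(\mu)$.

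*A coercivity estimate.* We claim that
$$
\|f\|_{\mathcal V}\le C\|L^*f\|_{\mathcal V'}\qquad\text{for centred }f\in\mathcal C, \tag{A.1}
$$
and likewise for $L$. We use the hypocoercivity argument of Dolbeault, Mouhot and Schmeiser [19].

Lemma 5.2 gives $\|f-\Pi_nf\|^2\le C\mathcal D(f)$. On functions of the angles,
$$
\Pi_nA^2=\sum_{k=0}^n(TX_k^2+a_kX_k),\qquad X_k=\partial_{r_k}-\partial_{r_{k+1}},
$$
where undefined derivatives are omitted. This is an elliptic operator on a torus, symmetric with respect to $\mu$.

Solve $\Pi_nA^2\chi=-\Pi_nf$ and put $g=A\chi$. Elliptic regularity gives $\|g\|_{\mathcal V}+\|Ag\|\le C\|\Pi_nf\|$. Moreover,
$$
\|\Pi_nf\|^2=\langle f-\Pi_nf,Ag\rangle-\langle L^*f,g\rangle-\mathcal D(f,g).
$$
Hence $\|f\|_{\mathcal V}^2\le C\big(\|L^*f\|^2_{\mathcal V'}+\mathcal D(f)\big)$. Since $\mathcal D(f)=-\langle L^*f,f\rangle$, this implies (A.1). The proof for $L$ is the same.

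*The inverse of $L^*$.* By (A.1) and the core property, the kernels of $L$ and $L^*$ consist of the constants. An element of $\mathcal V$ that annihilates $L^*\mathcal C$ lies in the kernel of $L$. Thus $L^*\mathcal C$ is dense in $\mathcal V'_0$, the space of functionals that vanish on constants.

It follows that $(L^*)^{-1}$ extends to a bounded map $K$ from $\mathcal V_0'$ to the centred elements of $\mathcal V$. For $\varphi\in\mathcal V_0'$, the function $K\varphi$ is the only centred solution of $\langle K\varphi,Lg\rangle=\varphi(g)$, $g\in\mathcal C$. By continuity, $\mathcal D(K\varphi)=-\varphi(K\varphi)$. Taking $U=KB_+w_n$ gives (4.1).

*The driven chain.* Its generator is $L+Y$, with
$$
Y=\tfrac{\tilde\gamma}2\big[\delta(\partial_n^2-\partial_0^2)+\omega(\partial_n-\partial_0)\big].
$$
We have $\|\partial_y^*f\|^2=\|\partial_yf\|^2+\|f\|^2/T$. So $Y^*$ maps $\mathcal V$ to $\mathcal V'_0$ with norm $O(|\delta|+|\omega|)$.

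For $f\in\mathcal V$ of integral one, the condition that $\langle f,(L+Y)g\rangle=0$ for all $g\in\mathcal C$ is equivalent to $f=1-KY^*f$. For small $(\delta,\omega)$ this equation has a unique solution, given by a convergent Neumann series.

Since the semigroup preserves $\mathcal C$, the signed measure $f\mu$ is invariant. Its positive and negative parts are then invariant too, and their densities lie in $\mathcal V$. Uniqueness forces the negative part to vanish. This proves Proposition 2.1.

*The first order terms.* Write $U^e$ and $U^p$ for the two functions $U$. Let $H$ and $P$ be the centred total energy and total momentum. Since $L^*\sum_xQ_x=B_-w_0+B_+w_n$, the first order term of the series is
$$
-KY^*1=\frac\delta{T^2}\Big(U^e-\frac H2\Big)+\frac\omega T\Big(U^p-\frac P2\Big).
$$
By (2.1), $H$ is orthogonal to the energy current and $P$ is orthogonal to the momentum current. This gives (4.2). ∎

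## Appendix B. Non-stationary behaviour of the currents

We prove Theorem 3.4. For $u$ in the domain of $L$, Dynkin's formula gives
$$
\mathbb E\Big[\Big(\int_0^tLu\,ds\Big)^2\Big]\le8\,\mathrm{Var}\,u+4t\,\mathcal D(u). \tag{B.1}
$$

We also need the following standard bound of Kipnis–Varadhan type [20]. Suppose that $|\langle g,f\rangle|\le N\mathcal D(f)^{1/2}$ for all $f\in\mathcal C$. Then $u=(t^{-1}-L)^{-1}g$ satisfies $t^{-1}\|u\|^2+\mathcal D(u)\le N^2$. Writing $g=t^{-1}u-Lu$ and using (B.1), we get
$$
\mathbb E\Big[\Big(\int_0^tg\,ds\Big)^2\Big]\le CN^2t. \tag{B.2}
$$

Take $\varepsilon=1/2$ in Proposition 4.3. The case $n<x_0$ is trivial. For $n\ge x_0$ write
$$
\sum_{x=1}^nj^A_x=\sum_{x<x_0}j^A_x+LF+g,\qquad g=R-(L-A)F .
$$
By (i) and (ii), $\mathrm{Var}\,F+\mathcal D(F)\le Cn$. Together with (iii), this shows that $g$ satisfies the hypothesis of (B.2) with $N^2=Cn$.

The time integrals of the three terms therefore have second moments at most $Ct^2$, $Cn(1+t)$ and $Cnt$. For $1\le t\le n$ their sum is at most $Cnt$. ∎
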